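# Semidefinite relaxations of graph matching are exact at constant noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard semidefinite relaxation of graph matching is exact for correlated Gaussian Wigner matrices up to a constant noise level. This answers a question of Ling. More generally, we start from an arbitrary weighted graph, possibly with symmetries, smooth it randomly, and allow adversarial noise comparable to the smoothing. The solution set is then exactly the convex hull of the optimal permutations. We also prove that for every positive correlation, a constant level of the sum-of-squares hierarchy is exact. Finally, we show that $G(n,1/2)$ can be matched in polynomial time after an adversary changes $(1/4-\varepsilon)n$ adjacencies at every vertex. The constant $1/4$ is optimal.

## 1. Introduction

### 1.1 The relaxations

Given symmetric $n\times n$ matrices $A,B$, graph matching asks for a permutation $\pi$ minimizing $\sum_{i,k}(A_{ik}-B_{\pi(i)\pi(k)})^2$. Put $Y^\pi_{ij,kl}=\mathbf 1\{\pi(i)=j,\ \pi(k)=l\}$. The **basic SDP** minimizes
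$$\operatorname{cost}(Y)=\sum_{i,j,k,l}(A_{ik}-B_{jl})^2\,Y_{ij,kl}$$
over the set $\mathcal Y$ of $n^2\times n^2$ matrices satisfying
$$Y\succeq0,\qquad Y\ge 0,\qquad \sum_{j,l}Y_{ij,kl}=1\ \ \forall i,k,\qquad \sum_{i,k}Y_{ij,kl}=1\ \ \forall j,l.$$
With $(A\otimes B)_{ij,kl}=A_{ik}B_{jl}$, we have $\operatorname{cost}(Y)=\|A\|_F^2+\|B\|_F^2-2\langle A\otimes B,Y\rangle$ on $\mathcal Y$.

Each $Y\in\mathcal Y$ is the Gram matrix of vectors $x_{ij}$. The constraints force all the sums $\sum_jx_{ij}$ and $\sum_ix_{ij}$ to equal one unit vector $u$. Thus $X_{ij}=\langle x_{ij},u\rangle$ is doubly stochastic, and $\sum_kY_{ij,kl}=\sum_lY_{ij,kl}=X_{ij}$.

The doubly nonnegative relaxations in [23, 13, 15] and the Gromov–Wasserstein relaxation in [5] impose or imply these constraints. Exactness results for $\mathcal Y$ therefore apply to all of them.

A **level-$\ell$ pseudo-permutation** ($\ell\ge2$) assigns to each $I\subseteq[n]$ with $|I|\le\ell$ a probability distribution on injections $\pi:I\to[n]$, subject to two conditions:

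- The distributions are consistent under restriction.
- Conditional on any positive-probability assignment of at most $\ell-2$ vertices, the matrix of probabilities of the events $\{\pi(i)=j,\pi(k)=l\}$ belongs to $\mathcal Y$.

The **level-$\ell$ relaxation** minimizes the cost of the unconditioned matrix $Y$. It is an SDP of size $n^{O(\ell)}$, and the degree-$2\ell$ sum-of-squares relaxation implies its constraints. When discussing running times we regard, as usual, a bounded SDP as solvable in time polynomial in its size.

Following Dym [9], a relaxation is **convex exact** if its set of optimal $Y$ is $\operatorname{conv}\{Y^\pi:\pi\text{ optimal}\}$. It is **exact** if this set is moreover a single point. All the relaxations are equivariant under relabeling, so we take the hidden relabeling to be the identity.

### 1.2 Previous results

Without noise, the doubly stochastic (DS) relaxation $\min\|AX-XB\|_F$ is exact for generic asymmetric graphs [1]. Dym [9] proved that it is generically convex exact for reflection groups with a full orbit, and that it always fails for certain other groups. He studied noise experimentally, using the SDP of [13] as ground truth because it is so often tight.

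The standard noisy benchmark is the *correlated Wigner model* $B=A+\sigma Z$. Here $A,Z$ are independent GOE matrices with $N(0,1)$ off-diagonal entries, and the correlation is $\rho=(1+\sigma^2)^{-1/2}$. The main guarantees for convex relaxations are as follows.

| Relaxation | Guarantee | Noise |
|---|---|---|
| SDP, Ling [15] | exact | $\sigma\lesssim n^{-4}/\log n$ |
| DS, Massoulié–Varma–Vassaux–Waldspurger [18] | almost all vertices, after rounding | $\sigma=o(n^{-1/2}/\log^4n)$ |
| Regularized quadratic, Fan–Mao–Wu–Xu [10] | all vertices, after rounding | $\sigma\lesssim1/\log n$ |

The DS minimizer is far from the true permutation once $\sigma\ge n^{-1/2+\varepsilon}$ [21]; see also [16]. Chen and Soh [6] give further deterministic conditions for SDP exactness. Ling observed exactness numerically at constant $\sigma$ and asked for a proof.

Specialized algorithms do recover the permutation at constant correlation [8, 17]. That of Ding and Li [8] works for every fixed $\rho>0$. These algorithms do not certify optimality. The best adversarial guarantee we know is due to Li [14] and allows corruption of a principal minor of order $o(n/\log^{20}n)$. For worst-case graphs, robust isomorphism has linear-level Lasserre gaps [19], while additive error $\varepsilon n^2$ is achievable in quasi-polynomial time [3].

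### 1.3 New results

Write $\|E\|_{\rm row}=\max_i(\frac1n\sum_kE_{ik}^2)^{1/2}$. This is at most $\max|E_{ik}|$. "With high probability" (w.h.p.) means with probability tending to $1$ as $n\to\infty$.

**Theorem 1 (convex exactness at constant noise).** For every $\gamma\ge1$ there are $\delta,c>0$ such that the following holds for large $n$. Let $G\le S_n$ have order at most $\gamma$, with at least $n/2$ vertices having trivial stabilizer. Let $A$ be a random $G$-invariant symmetric matrix whose values $A_e$, on the $G$-orbits $e$ of edges of $K_n$, are independent. Suppose that, for some $\tau>0$,
$$\sup_{x\in\mathbb R}\ \mathbb P(|A_e-x|\le\tau)\le\delta\qquad\text{for all }e.\tag{1}$$
Then, with probability at least $1-e^{-cn}$, simultaneously for all symmetric $E,F$ with
$$\|E\|_{\rm row},\ \|F\|_{\rm row}\le \frac{\tau}{36\sqrt\gamma},$$
the basic SDP for $(A+E,A+F)$ is convex exact, and every optimal permutation belongs to $G$.

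Taking $G$ trivial answers Ling's question: **the basic SDP is w.h.p. exact in the correlated Wigner model for all $\sigma\le\sigma_0$, where $\sigma_0>0$ is an absolute constant.**

The theorem makes no assumption on means or moments. It applies to *any* $G$-invariant matrix, such as the distance matrix of a symmetric shape, after adding an independent $N(0,s^2)$ variable to each edge orbit. One takes $\tau=\delta s$, so the tolerated noise is a constant multiple of $s$, independently of $n$. The noise may depend on $A$ and may break the symmetry. The group need not be a reflection group.

**Theorem 2 (every positive correlation).** Fix $K$. Let $A,B$ be symmetric with zero diagonal, with $(A_{ik},B_{ik})_{i<k}$ independent copies of a pair $(a,b)$. Assume that $a,b$ have mean $0$ and variance $1$, that $\mathbb Ee^{a^2/K^2},\mathbb Ee^{b^2/K^2}\le2$, and that $\rho=\mathbb E\,ab\ge n^{-1/7}$. There is a level
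$$\ell=O_K\big(\rho^{-2}\log^3(2/\rho)\big)$$
such that w.h.p., simultaneously for all symmetric $E,F$ with $\|E\|_{\rm row},\|F\|_{\rm row}\le\rho/200$, the identity is the unique optimum of the level-$\ell$ relaxation for $(A+E,A+F)$.

This covers the correlated Wigner model at every fixed $\sigma$, since the diagonals can be absorbed into $E,F$. It also covers positively correlated Erdős–Rényi graphs of constant density, since centering and rescaling the off-diagonal entries does not change the optimizers.

**Theorem 3 (robust isomorphism).** Fix $\beta\in(0,1/2]$ and $\varepsilon>0$, and put $\lambda=\beta^2/(\beta^2+(1-\beta)^2)$. Let $A$ be a random graph with independent edges, whose probabilities are arbitrary numbers in $[\beta,1-\beta]$. W.h.p. the following hold for all graphs $B$ on $n$ vertices.

(a) Suppose $B$ is obtained from $A$ by changing at most $(\lambda/2-\varepsilon)n$ adjacencies at each vertex and then relabeling. Then the relabeling is the only feasible point of an explicit SDP of size $n^{O(\varepsilon^{-2}\log(2/\varepsilon))}$. For $G(n,1/2)$ we have $\lambda/2=1/4$, and recovery is impossible with any larger constant.

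(b) Rounding a relaxation of level $O_\beta(1)$ gives a permutation whose cost is at most $1+16/\lambda$ times the optimum.

The noise level in Theorem 1 is optimal up to a constant factor, and the basic SDP does not suffice for Theorem 2:

**Proposition 4.** In the correlated Wigner model with fixed $\rho<1/(2\pi)$, w.h.p. neither the basic SDP nor the level-2 relaxation has a permutation among its optima.

We do not determine the best $\sigma_0$ or treat sparse graphs. We also do not settle whether rounding the unlifted DS relaxation succeeds beyond $\sigma=n^{-1/2}$.

### 1.4 Method

Join the candidate matches $(i,j)$ and $(k,l)$ when $A_{ik}$ is close to $B_{jl}$. A good permutation is then a near-clique of size $n$ in this *association graph* on $n^2$ vertices. This square-root scale is where spectral and semidefinite methods find planted cliques, and where fixing a few vertices gains any constant factor. Those ideas are due to Alon–Krivelevich–Sudakov [2] and Feige–Krauthgamer [11].

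There are two additional difficulties here. The $n^4$ entries depend on only about $n^2$ random variables. Also, exactness requires every error term to be proportional to the distance from the true solutions. For the first we use decoupling [7] and moment comparisons in the spirit of Pisier [20] and Bandeira–van Handel [4]. Lemma 9 and Proposition 10 deal with the second. Estimating row sums from a small sample of vertices, as we do in Section 4, is familiar from [3].

## 2. Random matrix estimates

The letter $C$ denotes absolute constants, and $\|\cdot\|$ is the operator norm. The standard concentration inequalities we use can be found in [22].

Partition the edges of $K_N$ into classes of size at most $\gamma$, and let $M_e$ be the adjacency matrix of class $e$. A closed walk is *even* if it uses each class an even number of times. Throughout, $\epsilon_e,\epsilon'_e$ are independent uniform signs.

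**Lemma 5.** Let $\zeta_e$ be independent with $\mathbb Ee^{t\zeta_e}\le e^{\kappa^2t^2/2}$ for all $t$, and let $S=\sum\zeta_eM_e$. Then
$$\mathbb P(\|S\|>t)\le2\cdot9^Ne^{-t^2/(16\gamma\kappa^2)},\qquad \mathbb E\operatorname{tr}S^{2p}\le N\big(C\gamma\kappa^2(N+p)\big)^p.$$

*Proof.* For a unit vector $x$, Cauchy–Schwarz gives $\sum_e(x^TM_ex)^2\le2\gamma$. So $x^TSx$ is subgaussian with variance proxy $2\gamma\kappa^2$. On a $1/4$-net of the sphere with at most $9^N$ points, $\|S\|\le2\max|x^TSx|$. A union bound gives the tail estimate, and integrating it gives the moment estimate. ∎

For $\zeta_e=\epsilon_e$, the expected trace is the number $W(N,p)$ of even closed walks of length $2p$.

**Lemma 6 (decoupling).** Let $\xi_e$ be independent, let $\xi'$ be an independent copy of $\xi$, and let $H_{ef}(x,y)$ be bounded matrix-valued functions. Put
$$H^\circ_{ef}(x,y)=H_{ef}(x,y)-\mathbb EH_{ef}(\xi_e,y)-\mathbb EH_{ef}(x,\xi'_f)+\mathbb EH_{ef}(\xi_e,\xi'_f).$$
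For $q\ge1$,
$$\mathbb E\Big\|\sum_{e\ne f}H^\circ_{ef}(\xi_e,\xi_f)\Big\|^q\le16^q\,\mathbb E\Big\|\sum_{e\ne f}\epsilon_e\epsilon'_fH_{ef}(\xi_e,\xi'_f)\Big\|^q.$$

*Proof.* The sum on the left is four times the average, over uniformly random index sets $I$, of its part with $e\in I$, $f\notin I$. For fixed $I$, replacing $\xi_f$ by $\xi'_f$ preserves the law of that part. The result is the conditional expectation of $\sum_{e\ne f}H^\circ_{ef}(\xi_e,\xi'_f)$ given $(\xi_e)_{e\in I}$ and $(\xi'_f)_{f\notin I}$. Apply Jensen's inequality. Then apply the usual symmetrization inequality in $\xi$ and in $\xi'$, losing a factor $2$ each time. ∎

**Lemma 7.** Let the classes be the edge orbits in Theorem 1, and assume (1) with $\delta<1$. Put $h(x,y)=\mathbf 1\{|x-y|\le\tau\}$, and let $h^\circ_{ef}$ be its centering with respect to $A_e,A_f$, as in Lemma 6. With probability at least $1-e^{-n}$, the matrix
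$$T^\circ=\sum_{e\ne f}h^\circ_{ef}(A_e,A_f)\,M_e\otimes M_f$$
satisfies $\|T^\circ\|\le C\gamma n/\sqrt{\log(1/\delta)}$.

*Proof.* Let $T'=\sum_{e\ne f}\epsilon_e\epsilon'_fh(A_e,A'_f)M_e\otimes M_f$, where $A'$ is an independent copy of $A$. Expand $\mathbb E\operatorname{tr}(T')^{2n}$ over pairs of closed walks. Only pairs of even walks contribute. Condition on $A'$ and keep one factor $h$ for each class used by the first walk. By (1), a pair whose first walk uses $v$ classes contributes at most $\delta^v$. Hence
$$\mathbb E\operatorname{tr}(T')^{2n}\le W(n,n)\;\mathbb E\operatorname{tr}\Big(\sum_e\epsilon_e\chi_eM_e\Big)^{2n},$$
where the $\chi_e$ are independent Bernoulli$(\delta)$ variables.

Put $\kappa^2=1/\log(1/\delta)$. For every integer $k\ge1$,
$$\mathbb E(\epsilon_e\chi_e)^{2k}=\delta\le(\kappa^2k/\mathrm e)^k\le\kappa^{2k}(2k-1)!!.$$
So the moments of $\epsilon_e\chi_e$ are dominated by those of $N(0,\kappa^2)$, and Lemma 5 gives $\mathbb E\|T'\|^{2n}\le n^2(C\gamma\kappa n)^{2n}$. Lemma 6 and Markov's inequality finish the proof. ∎

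Call $(U,V)$ a **bounded pair** if $U,V$ are symmetric with zero diagonal, their entries are centered and bounded by $1$ in absolute value, and the pairs $(U_{ik},V_{ik})_{i<k}$ are independent. The dependence between $U_{ik}$ and $V_{ik}$ is arbitrary.

**Lemma 8.** Let $(U,V)$ be a bounded pair, and let $p$ be an integer with $\log n\le p\le n$. Fix $S'\subseteq[n]^2$ such that $|\{i:(i,j)\in S'\}|\le p$ for every $j$. Let $S=\{(i,j)\in S':i\ne j\}$. With probability at least $1-e^{-p}$, the $S\times S'$ submatrix of $U\otimes V$ has norm at most $C\sqrt{np}$.

*Proof.* Take single edges as classes, so that $U\otimes V=\sum_{e,f}U_eV_fM_e\otimes M_f$. In a row $(i,j)$ with $i\ne j$, terms with $e=f$ occur only in column $(j,i)$. They contribute a matrix of norm at most $1$.

It remains to bound the $S'\times S'$ submatrix of the sum over $e\ne f$. Its kernel is already centered. Let $T'$ be its decoupled version from Lemma 6. Then $\mathbb E\operatorname{tr}(T')^{2p}$ is at most the number of pairs of even closed walks $(i_t),(j_t)$ of length $2p$ with $(i_t,j_t)\in S'$ for all $t$.

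Fix $(j_t)$ and the pattern of equalities among the $i_t$. An even walk uses at most $p$ distinct edges, so the pattern has $v\le p+1$ distinct vertices. It has at most $p^v$ admissible labelings. In $K_{2p}$ the same pattern has $2p(2p-1)\cdots(2p-v+1)\ge p^v$ labelings. Therefore
$$\mathbb E\operatorname{tr}(T')^{2p}\le W(n,p)\,W(2p,p)\le2pn\,(Cnp)^p.$$
Since $p\ge\log n$, Lemma 6 and Markov's inequality give the claim. ∎

## 3. Proof of Theorem 1

### 3.1 Distance from the symmetries

Call a quadruple $(ij,kl)$ *aligned* if $(j,l)=(gi,gk)$ for some $g\in G$. Let $\mathcal N$ be the set of non-aligned quadruples with $i\ne k$ and $j\ne l$. Write $Y(\mathcal N)$ for the sum of the entries of $Y$ on $\mathcal N$. The following lemma is deterministic.

**Lemma 9.** For each $Y\in\mathcal Y$ there are $\bar Y\in\operatorname{conv}\{Y^g:g\in G\}$ and numbers $m_i\ge0$, with sum $m$, such that:

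(a) $Y_{ij,kl}-\bar Y_{ij,kl}\ge-d_{ik}$, where $d_{ik}=3(m_i+m_k+m/n)$.

(b) $Y(\mathcal N)\ge(n/2-18\gamma)m$.

(c) Let $T$ be symmetric and vanish on aligned quadruples. Put $t^g_{ij}=\sum_kT_{ij,k(gk)}$ and $b=\max_{g,i,j}|t^g_{ij}|$. Then $\langle T,Y\rangle\le(2\|T\|+4b)m$.

*Proof.* Let $\mathcal F$ be the set of vertices with trivial stabilizer. Define
$$z_g=\frac1{|\mathcal F|}\sum_{r\in\mathcal F}x_{r,gr},\qquad p_g=\langle z_g,u\rangle,\qquad p_*=1-\sum_gp_g.$$
Any two vectors in the cone generated by the $x_{ij}$ have nonnegative inner product. This cone contains $u$, $z_g$ and $u-x_{ij}$. It also contains $u-\sum_gz_g$, because the vertices $gr$ are distinct when $r\in\mathcal F$. Thus all terms on the right of
$$m_i:=1-\sum_g\langle z_g,x_{i,gi}\rangle=p_*+\sum_g\langle z_g,u-x_{i,gi}\rangle\tag{2}$$
are nonnegative. Averaging (2) over $i\in\mathcal F$ gives
$$\sum_{g\ne g'}\langle z_g,z_{g'}\rangle\le\sum_g\langle z_g,u-z_g\rangle\le2m/n.\tag{3}$$

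Put $w_{ij}=\sum_{g:gi=j}z_g$ and $\Delta_{ij}=x_{ij}-w_{ij}$. We have $\sum_j\|x_{ij}\|^2\le1$, $\sum_j\|w_{ij}\|^2\le\|\sum_gz_g\|^2\le1$, and $\sum_j\langle x_{ij},w_{ij}\rangle=1-m_i$. Hence
$$\sum_j\|\Delta_{ij}\|^2\le2m_i.\tag{4}$$
We also have the identity
$$Y_{ij,kl}=\langle w_{ij},x_{kl}\rangle+\langle x_{ij},w_{kl}\rangle-\langle w_{ij},w_{kl}\rangle+\langle\Delta_{ij},\Delta_{kl}\rangle.\tag{5}$$

(a) Set $\bar Y=\sum_gp_gY^g+p_*Y^{\rm id}$. Let $q$ be the sum of $p_g$ over those $g$ with $gi=j$ and $gk=l$. By (2), the first two inner products in (5) are at least $q-m_k$ and $q-m_i$. By (3) and $\|z_g\|^2\le p_g$, the third is at most $q+2m/n$. By (4), the fourth is at least $-m_i-m_k$. Finally, $\bar Y_{ij,kl}\le q+p_*\le q+m_i$.

(b) For $r\in\mathcal F$ and any $k$, the non-aligned quadruples $(rj,kl)$ have total mass $1-\sum_g\langle x_{r,gr},x_{k,gk}\rangle$. Summing over $r$ and $k$ gives $|\mathcal F|m\ge nm/2$.

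We must discard the quadruples with $i=k$ or $j=l$. For fixed $i$, the quadruples $(ij,il)$ have mass $1$ under both $Y$ and $\bar Y$, and $\bar Y$ is supported on the at most $\gamma$ aligned ones. By (a), the non-aligned ones have $Y$-mass at most $\gamma d_{ii}$. Likewise, for fixed $j$, the non-aligned quadruples $(ij,kj)$ have mass at most $\sum_gd_{gj,gj}$. Since $\sum_id_{ii}=9m$, we discard at most $18\gamma m$.

(c) By (5) and the symmetry of $T$,
$$\langle T,Y\rangle=\sum T_{ij,kl}\langle\Delta_{ij},\Delta_{kl}\rangle+\sum_{g,i,j}t^g_{ij}\langle2x_{ij}-w_{ij},z_g\rangle.$$
The first sum is at most $2m\|T\|$ by (4). In the second, $t^g_{ij}=0$ when $j=gi$. Over the remaining triples $(g,i,j)$, the nonnegative numbers $\langle x_{ij},z_g\rangle$ sum to at most $m$ by (2). The nonnegative numbers $\langle w_{ij},z_g\rangle$ sum to at most $2m$ by (3). So the second sum is at most $4bm$. ∎

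### 3.2 Linear growth of the noiseless cost

We claim that with probability at least $1-e^{-cn}$, every $Y\in\mathcal Y$ satisfies
$$\sum(A_{ik}-A_{jl})^2Y_{ij,kl}\ge\tau^2nm/6.\tag{6}$$

Choose $\delta\le1/8$ so small that Lemma 7 gives $\|T^\circ\|\le n/100$. Each sum $\sum_kT^\circ_{ij,k(gk)}$ has mean zero and $n$ terms, each bounded by $2$ and depending on two of the variables $A_e$. Each variable affects at most $2\gamma$ terms. The squared bounded-difference constants therefore sum to at most $64\gamma n$. By McDiarmid's inequality and a union bound, all these sums are at most $n/100$ in absolute value, except with exponentially small probability.

Let $T^1$ be the indicator matrix of the quadruples in $\mathcal N$ for which $\{i,k\}$ and $\{j,l\}$ lie in the same edge orbit. Such a quadruple has $(k,l)=(g^{-1}j,gi)$ for some $g$. Thus $T^1$ is symmetric with row sums at most $\gamma$.

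The matrix $T=T^\circ+T^1$ is supported on $\mathcal N$. For large $n$, Lemma 9 gives $Y(\mathcal N)\ge nm/3$ and
$$\langle T,Y\rangle\le6(n/100+\gamma)m\le nm/12\le Y(\mathcal N)/4.$$
By (1), $h\le h^\circ_{ef}+2\delta$. Hence $h(A_{ik},A_{jl})\le T_{ij,kl}+2\delta$ on $\mathcal N$. Since $Y\ge0$, the quadruples in $\mathcal N$ with $|A_{ik}-A_{jl}|\le\tau$ have mass at most $(1/4+2\delta)Y(\mathcal N)\le Y(\mathcal N)/2$. The others have mass at least $nm/6$, which proves (6).

### 3.3 Adding the noise

Put $\eta=\tau/(36\sqrt\gamma)$, and define
$$Q_{ij,kl}=(A_{ik}+E_{ik}-A_{jl}-F_{jl})^2+2E_{ik}^2+2F_{jl}^2.$$
The last two terms have the same inner product with every member of $\mathcal Y$. So the cost for the noisy pair satisfies $\operatorname{cost}(Y)-\operatorname{cost}(\bar Y)=\langle Q,Y-\bar Y\rangle$.

On non-aligned quadruples, $\bar Y=0$ and $Q_{ij,kl}\ge\frac12(A_{ik}-A_{jl})^2$. On aligned quadruples, $A_{ik}=A_{jl}$ and $0\le Q_{ij,kl}\le4(E_{ik}^2+F_{jl}^2)$. By (6) and Lemma 9(a),
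$$\begin{aligned}\operatorname{cost}(Y)-\operatorname{cost}(\bar Y)&\ge\frac{\tau^2nm}{12}-4\sum_{g}\sum_{i,k}(E_{ik}^2+F_{gi,gk}^2)\,d_{ik}\\&\ge\Big(\frac{\tau^2}{12}-72\gamma\eta^2\Big)nm=\frac{\tau^2nm}{36}.\end{aligned}$$

Every minimizer therefore has $m=0$. Then $Y\ge\bar Y$ entrywise, and the two matrices have the same total mass, so $Y=\bar Y$. As the cost is linear, the minimizers are exactly the convex combinations of the cheapest $Y^g$. For an optimal permutation $\pi$, the matrix $Y^\pi$ is one of these combinations. Being a $0/1$ matrix, it equals some $Y^g$. ∎

## 4. The effect of conditioning

For a pseudo-permutation, let $\tilde{\mathbb E}$ denote expectation, computed term by term from the local distributions. Write $M=\{i:\pi(i)\ne i\}$ for the set of moved vertices, and put $\nu=\tilde{\mathbb E}|M|=n-\operatorname{tr}X$. If $\nu=0$, the pseudo-permutation is the identity.

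**Proposition 10.** Let $(U,V)$ be a bounded pair, and let $R$ be an integer with $16\le R\le n^{1/3}$. Put $\varepsilon_R=C\sqrt{\log R/R}$ for a sufficiently large absolute constant $C$. W.h.p., every pseudo-permutation of level $3R+2$ satisfies
$$\Big|\tilde{\mathbb E}\sum_{i,k\in M}U_{ik}V_{\pi(i)\pi(k)}\Big|\le\varepsilon_Rn\nu,\qquad\Big|\tilde{\mathbb E}\sum_{i,k\in M}U_{ik}V_{\pi(i)k}\Big|\le\varepsilon_Rn\nu.\tag{7}$$

The idea is that only matches $(i,j)$ with a large row average matter. A few sampled matches reveal which these are. After conditioning on the sample, they form a sparse set to which Lemma 8 applies.

*Proof.* Put $\theta=\sqrt{2\log R/R}$.

**Step 1: an event depending only on $U,V$.** A *list* is a sequence $(s_a,t_a,c_a)_{a\le R}$, where the $s_a$ are distinct vertices, the $t_a$ are vertices, and $c_a\in\{0,\pm1\}$. Its *score* at $(i,j)$ is
$$\frac1R\sum_{a=1}^Rc_aU_{is_a}V_{jt_a}.$$
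A *datum* consists of two lists and a set $\Sigma$ of at most $4R$ vertices containing all their vertices. There are $n^{O(R)}$ data. Given a datum, let $S$ be the set of $(i,j)$ with $i\ne j$ and $i,j\notin\Sigma$ at which at least one score exceeds $\theta$ in absolute value. Let $S'=S\cup\{(k,k):k\notin\Sigma\}$. We claim that w.h.p., for all data,
$$\|(U\otimes V)_{S\times S'}\|\le Cn/\sqrt R.\tag{8}$$

Fix a datum and $j\notin\Sigma$, and condition on $(V_{jt})_{t\in\Sigma}$. The events $\{(i,j)\in S\}$, for $i\notin\Sigma\cup\{j\}$, are then independent. By Hoeffding's inequality each has probability at most $4e^{-R\theta^2/2}=4/R$. By Chernoff's bound, at most $8n/R$ of them occur, except with probability $e^{-n/R}$.

The set $S'$ is determined by the entries on edges meeting $\Sigma$. These are independent of the entries on $[n]\setminus\Sigma$, which are the only ones appearing in (8). So we may apply Lemma 8 conditionally, with $p=\lceil8n/R\rceil+1$. The total failure probability is at most $n^{O(R)}e^{-n/R}=o(1)$.

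From now on, fix $U,V$ satisfying (8) and a pseudo-permutation.

**Step 2: sampling.** Call a pair $(i,j)$ *moved* if $i\ne j$. For moved pairs define
$$\Lambda((i,j),(k,l))=\pm U_{ik}V_{jl}\quad\text{(case I)},\qquad \Lambda((i,j),(k,l))=\pm U_{ik}V_{jk}\quad\text{(case II)},$$
with a fixed choice of sign. Set $\Lambda=0$ if either pair is not moved.

Draw $3R+2$ vertices independently and uniformly. Then draw their images from the local distribution on the set drawn. This produces an exchangeable sequence of pairs $(v,\pi(v))$. Name them $\omega$, $\omega'$, and three blocks $P_1,P_2,P_3$ of $R$ pairs each. Each pair is moved with probability $\alpha=\nu/n$. By consistency, the first coordinates of any subfamily are independent of all the remaining pairs. To prove (7), it suffices to show
$$\mathbb E\Lambda(\omega,\omega')\le\varepsilon_R\alpha.\tag{9}$$

If $y_1,\dots,y_{2R}\in[-1,1]$ are exchangeable, then
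$$\mathbb E\Big|\frac1R\sum_{a=1}^R(y_a-y_{R+a})\Big|\le\frac2{\sqrt R}.\tag{10}$$
Indeed, swapping $y_a$ and $y_{R+a}$ shows that the differences are orthogonal in $L^2$.

Define
$$D_1(\omega)=\frac1R\sum_{\zeta\in P_1}\Lambda(\omega,\zeta),\qquad\varphi=\operatorname{sign}(D_1)\mathbf 1\{|D_1|>\theta\}.$$
Then $\mathbb E\Lambda(\omega,\omega')=\mathbb ED_1(\omega)\le\mathbb E[\varphi(\omega)D_1(\omega)]+\theta\alpha$. Keeping $\varphi$ fixed, replace the average $D_1$ by the corresponding average over $P_3$. Both averages vanish unless $\omega$ is moved. By (10), conditional on $\omega$, the error is at most $2\alpha/\sqrt R$. Exchangeability now gives
$$\mathbb E\Lambda(\omega,\omega')\le\mathbb E[\varphi(\omega)\Lambda(\omega,\omega')]+(\theta+2/\sqrt R)\alpha.$$

Next define
$$D_2(\omega')=\frac1R\sum_{\zeta\in P_2}\varphi(\zeta)\Lambda(\zeta,\omega'),\qquad\psi=\operatorname{sign}(D_2)\mathbf 1\{|D_2|>\theta\}.$$
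Repeat the argument, comparing $P_2$ with $P_3$ conditional on $(P_1,\omega')$. We obtain
$$\mathbb E\Lambda(\omega,\omega')\le\mathbb E[\varphi(\omega)\Lambda(\omega,\omega')\psi(\omega')]+(2\theta+4/\sqrt R)\alpha.\tag{11}$$

**Step 3: collisions.** Call the pairs in $P_1\cup P_2$ *seeds*, and let $\Sigma$ be the set of all their coordinates. The probability that $\omega$ is moved and two seeds have the same first coordinate is at most $2R^2\alpha/n$.

Let $\omega=(i,j)$, and let $(s,t)$ be a seed. Each of the events $\{i\ne j,\ s=i\}$ and $\{i\ne j,\ s=j\}$ has probability $\alpha/n$. By injectivity, $t=j$ implies $s=i$. If $i\ne j$ and $t=i$, then the seed is moved. Since $i$ is independent of the seed, this event also has probability at most $\alpha/n$. The same bounds hold for $\omega'$.

Thus, in the expectation on the right of (11), we may restrict to distinct seeds and to $\omega,\omega'$ avoiding $\Sigma$. The error is at most $(2R^2+12R)\alpha/n\le14\alpha/R$.

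**Step 4: the spectral bound.** Condition on the seeds. Let $Y'\in\mathcal Y$ be the conditioned matrix, with Gram vectors $x'_{ij}$. The conditional law of $(\omega,\omega')$ is $Y'/n^2$. The number $\nu'=\sum_{i\ne j}\|x'_{ij}\|^2$ is the conditional expected number of moved vertices, so $\mathbb E\nu'=\nu$.

On moved pairs, $D_1$ is the score of a list; in case II, take $t_a=s_a$. In case I, $D_2$ is also the score of a list. In case II, use the first list twice. Together with $\Sigma$, this gives a datum and hence sets $S,S'$.

For $(i,j)\in S$ put $a_{ij}=\varphi(i,j)x'_{ij}$. Define vectors indexed by $S'$ as follows, with unspecified vectors equal to zero:

- In case I, $b_{kl}=\psi(k,l)x'_{kl}$ for $(k,l)\in S$.
- In case II, $b_{kk}=\sum_{l\notin\Sigma\cup\{k\}}\psi(k,l)x'_{kl}$ for $k\notin\Sigma$.

For fixed $k$ the vectors $x'_{kl}$ are orthogonal, because they represent disjoint events. Hence $\sum\|a_{ij}\|^2\le\nu'$ and $\sum\|b_{kl}\|^2\le\nu'$. By (8), the restricted conditional expectation is
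$$\pm\frac1{n^2}\sum_{(i,j)\in S}\ \sum_{(k,l)\in S'}U_{ik}V_{jl}\langle a_{ij},b_{kl}\rangle\le\frac{C\nu'}{n\sqrt R}.$$
Averaging over the seeds gives at most $C\alpha/\sqrt R$. Together with (11) and Step 3, this proves (9). ∎

We also need two elementary estimates. Each $(UV)_{ij}$ is a sum of independent bounded terms, and has mean zero when $i\ne j$. Hoeffding's inequality and Lemma 5 show that w.h.p.
$$\max_{i,j}|(UV)_{ij}-\mathbb E(UV)_{ij}|\le\varepsilon_Rn,\qquad\|U\circ V-\mathbb E(U\circ V)\|\le\varepsilon_Rn,\tag{12}$$
where $\circ$ is the entrywise product.

## 5. Proof of Theorem 2

For a pseudo-permutation and symmetric matrices $U,V$, define the bilinear form
$$\Gamma(U,V)=\tilde{\mathbb E}\sum_{i,k}U_{ik}\big(V_{\pi(i)\pi(k)}-V_{ik}\big).$$
We must show that $\Gamma(A+E,B+F)<0$ whenever $\nu>0$.

**Bounded entries.** Let $(U,V)$ be a bounded pair with $\mathbb EU_{ik}V_{ik}=\rho_1\ge0$ for all $i\ne k$. The expression $V_{\pi(i)\pi(k)}-V_{\pi(i)k}-V_{i\pi(k)}+V_{ik}$ vanishes unless $i,k\in M$. Hence
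$$\Gamma(U,V)=2\tilde{\mathbb E}\sum_{i\in M}\big[(UV)_{i\pi(i)}-(UV)_{ii}\big]+\tilde{\mathbb E}\sum_{i,k\in M}U_{ik}\big[V_{\pi(i)\pi(k)}-2V_{\pi(i)k}+V_{ik}\big].$$
By (12), the first term is at most $(-2\rho_1(n-1)+4\varepsilon_Rn)\nu$. The matrix with entries $\tilde{\mathbb E}\mathbf 1\{i,k\in M\}$ is the Gram matrix of the vectors $u-x_{ii}$. It has trace $\nu$, and its off-diagonal entries sum to at most $(n-1)\nu$. So (12) also gives
$$\tilde{\mathbb E}\sum_{i,k\in M}U_{ik}V_{ik}\le\big(\rho_1(n-1)+\varepsilon_Rn\big)\nu.$$
Applying (7) to the two remaining terms, we conclude that at level $3R+2$,
$$\Gamma(U,V)\le(-\rho_1+9\varepsilon_R)\,n\nu.\tag{13}$$

**Stability.** For arbitrary symmetric $U,V$,
$$|\Gamma(U,V)|\le4n\nu\,\|U\|_{\rm row}\|V\|_{\rm row}.\tag{14}$$
Indeed, only terms with $i\in M$ or $k\in M$ contribute, so by symmetry
$$|\Gamma(U,V)|\le2\sum_{i\ne j}\sum_{k,l}Y_{ij,kl}\,|U_{ik}|\,\big(|V_{jl}|+|V_{ik}|\big).$$
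The matrix $(Y_{ij,kl})_{k,l}$ has all row and column sums equal to $X_{ij}$. By Cauchy–Schwarz, the inner sum is at most $2nX_{ij}\|U\|_{\rm row}\|V\|_{\rm row}$. This proves (14).

**Truncation.** Put $c=1/200$. Choose $L=O_K(\sqrt{\log(2/\rho)})$ so that $\mathbb E[a^2\mathbf 1\{|a|>L\}]\le(c\rho)^2/16$, and likewise for $b$. Let
$$\bar a=a\mathbf 1\{|a|\le L\}-\mathbb E[a\mathbf 1\{|a|\le L\}].$$
Define $\bar b$ and the matrices $\bar A,\bar B$ in the same way. Then $(\bar A/2L,\bar B/2L)$ is a bounded pair, and $\mathbb E\bar a\bar b\ge\rho/2$ by Cauchy–Schwarz.

Since $\rho^4n\ge n^{3/7}$, Bernstein's inequality gives, w.h.p.,
$$\|A-\bar A\|_{\rm row},\ \|B-\bar B\|_{\rm row}\le c\rho,\qquad\|A\|_{\rm row},\ \|B\|_{\rm row}\le3/2.$$
Write $A+E=\bar A+A'$ and $B+F=\bar B+B'$. Then $A',B'$ have row norm at most $2c\rho$, while $\bar A$ and $B+F$ have row norm at most $2$. By (13) and (14),
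$$\begin{aligned}\Gamma(A+E,B+F)&=\Gamma(\bar A,\bar B)+\Gamma(A',B+F)+\Gamma(\bar A,B')\\&\le\big(-\rho/2+36L^2\varepsilon_R+32c\rho\big)n\nu.\end{aligned}$$
Choose $R=O_K(\rho^{-2}\log^3(2/\rho))$ with $36L^2\varepsilon_R\le\rho/8$. For large $n$ we have $R\le n^{1/3}$, as required. The last bound is then at most $-\rho n\nu/5$. ∎

**Remark.** Suppose instead that an adversary replaces up to $(c\rho/4L)^2n$ entries of each row by arbitrary numbers, preserving symmetry. Clip the observed entries to $[-L,L]$. The corruption then has row norm at most $c\rho/2$, and w.h.p. so does the effect of clipping the clean matrix. Theorem 2 therefore applies. For fixed $\rho$, this allows corruption of a constant fraction of all entries, and in particular of a principal minor of linear order, compared with order $o(n/\log^{20}n)$ in [14].

## 6. Proof of Theorem 3

Apply (7) and (12) to $U=V=A-\mathbb EA$. W.h.p., every pseudo-permutation of level $3R+2$ satisfies
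$$\begin{aligned}\tilde{\mathbb E}\sum_{i\in M}\sum_kU_{ik}U_{\pi(i)\pi(k)}&=\tilde{\mathbb E}\sum_{i\in M}(U^2)_{i\pi(i)}+\tilde{\mathbb E}\sum_{i,k\in M}U_{ik}\big(U_{\pi(i)\pi(k)}-U_{\pi(i)k}\big)\\&\le3\varepsilon_Rn\nu.\end{aligned}$$
For $i\ne k$ and $j\ne l$, the product $U_{ik}U_{jl}$ is at least $\beta^2$ if $A_{ik}=A_{jl}$. Otherwise it is at least $-(1-\beta)^2$. Hence, for a suitable $R=O(\varepsilon^{-2}\log(2/\varepsilon))$ and large $n$,
$$D:=\tilde{\mathbb E}\sum_{i\in M}\sum_k\mathbf 1\{A_{ik}\ne A_{\pi(i)\pi(k)}\}\ge\frac{\beta^2(n-1)-3\varepsilon_Rn}{\beta^2+(1-\beta)^2}\,\nu\ge(\lambda-\varepsilon)n\nu.\tag{15}$$
This event does not involve $B$.

**(a)** Consider the pseudo-permutations of level $3R+2$ satisfying the linear constraints
$$\sum_{k,l}Y_{ij,kl}\mathbf 1\{A_{ik}\ne B_{jl}\}\le(\lambda/2-\varepsilon)nX_{ij}\qquad\text{for all }i,j.$$
The true relabeling, which we take to be the identity, is feasible. Since $\sum_kY_{ij,kl}=X_{ij}$, the hypothesis on $B$ also gives
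$$\sum_{k,l}Y_{ij,kl}\mathbf 1\{B_{jl}\ne A_{jl}\}\le(\lambda/2-\varepsilon)nX_{ij}.$$
Add the two inequalities and sum over $i\ne j$. Every feasible point has $D\le(\lambda-2\varepsilon)n\nu$, so (15) forces $\nu=0$.

For optimality, note that in $G(n,1/2)$ the vertices $1$ and $2$ w.h.p. disagree on $(1/2+o(1))n$ other vertices. Remove half of these disagreements by changing edges at $1$, and the rest by changing edges at $2$. This makes at most $(1/4+o(1))n$ changes at each vertex. The transposition $(1\,2)$ is an automorphism of the resulting graph, so two different relabelings produce the same input.

**(b)** Use (15) with $\varepsilon=\lambda/2$. Relabel $B$ so that the identity is optimal, with cost $\mathrm{OPT}$. For an optimum $Y$ of the relaxation, the triangle inequality gives
$$\lambda n\nu/2\le D\le\operatorname{cost}(Y)+\mathrm{OPT}\le2\,\mathrm{OPT}.$$
The pairs with $X_{ij}>1/2$ form a partial matching. Extend it arbitrarily to a permutation. At most $2\nu$ vertices have $X_{ii}\le1/2$, so this permutation moves at most $2\nu$ vertices. Its cost is at most $\mathrm{OPT}+4n\nu\le(1+16/\lambda)\mathrm{OPT}$. ∎

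## 7. Proof of Proposition 4

Rescale $B$ to have unit off-diagonal variance. This does not change the optimizers. Let $J$ be the all-ones matrix and $\Pi=I-J/n$.

Let $S$ be the entrywise sign of $A$, with zero diagonal, and let $r_i$ be its row sums. Put
$$a_i=\frac1{n-2}\Big(r_i-\frac{\sum_kr_k}{2n-2}\Big),\qquad\hat A=S-a\mathbf 1^T-\mathbf 1a^T+2\operatorname{diag}(a).$$
Then $\hat A$ has zero diagonal and zero row sums, so $\hat A=\Pi(S+2\operatorname{diag}(a))\Pi$. W.h.p. $\max|a_i|=o(1)$, and $\|S\|\le(2+o(1))\sqrt n$ by the Füredi–Komlós bound for symmetric random sign matrices [12]. Thus
$$\|\hat A\|\le(2+o(1))\sqrt n,\qquad\max|\hat A_{ik}|\le1+o(1),\qquad\langle A,\hat A\rangle=\big(\sqrt{2/\pi}+o(1)\big)n^2.$$
Define $\hat B$ in the same way. Fix $\theta$ with $\pi\rho/2<\theta<1/4$, and set
$$Y=\frac{J\otimes J}{n^2}+\frac{\Pi\otimes\Pi}{n-1}+\frac{\theta\,\hat A\otimes\hat B}{n(n-1)}.$$

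The first two terms are the average of all the lifted permutations. The third preserves all marginals. It changes only entries with $i\ne k$ and $j\ne l$, where that average equals $1/(n(n-1))$, so $Y\ge0$. It acts on the range of $\Pi\otimes\Pi$ with norm less than $1/(n-1)$, so $Y\succeq0$. Thus $Y$ is feasible at level 2, and
$$\langle A\otimes B,Y\rangle=(2\theta/\pi+o(1))n^2.$$

For a fixed permutation $g$, the value $\langle A\otimes B,Y^g\rangle$ has mean at most $\rho n^2+O(n)$. It is a quadratic form of bounded operator norm in $O(n^2)$ independent standard Gaussians. By the Hanson–Wright inequality, it exceeds its mean by $n^{7/4}$ with probability $e^{-\Omega(n^{3/2})}$. A union bound over the $n!$ permutations shows that w.h.p. they all have value at most $(\rho+o(1))n^2$. Since $2\theta/\pi>\rho$, the point $Y$ has strictly smaller cost than every permutation. ∎
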